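\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{conjB}{Conjecture $\mathrm{B}_d$}
\newtheorem*{conjC}{Conjecture $\mathrm{C}_n$}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{fact}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cln}{Claim}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ver}{\mathsf{V}}
\DeclareMathOperator{\Spec}{Spec}
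\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\hgt}{ht}

\title{On the quasi-$F$-split height of log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{log canonical singularities, $F$-pure singularities, quasi-$F$-splitting}
\subjclass[2020]{Primary 14B05; Secondary 13A35, 14E30, 14F30}

\begin{document}

\begin{abstract}
A log canonical singularity $x\in X$ in characteristic zero, isolated or not, determines a Calabi--Yau variety $V$ of dimension $\mu=\mu(x\in X)$.
We prove that, modulo every sufficiently large prime, the quasi-$F$-split height of $x\in X$ equals the Artin--Mazur height of $V$.
In particular, the theorem of Fujino and Takagi that $\mu\le 2$ implies dense $F$-pure type holds with no hypothesis on the non-log-terminal locus.
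We also obtain quasi-$F$-splitting at all large primes when $\mu\le 1$, and at a dense set of primes when $\mu=3$ and the Picard--Fuchs system of $V$ has rank at least three.
\end{abstract}

\maketitle

\section*{Introduction}

Log canonical singularities in characteristic zero are expected to be exactly the normal $\Q$-Gorenstein singularities of dense $F$-pure type, that is, those whose reductions are Frobenius split at a dense set of primes.
One implication is due to Hara--Watanabe \cite{HW}.
The other is known for log terminal singularities by Hara \cite{Ha} and Mehta--Srinivas \cite{MeS}, and is open in general.

\begin{conjC}
Every $n$-dimensional log canonical singularity over an algebraically closed field of characteristic zero is of dense $F$-pure type.
\end{conjC}

Takagi \cite{Ta} deduced this from the weak ordinarity conjecture of Musta\c{t}\u{a}--Srinivas \cite{MS}, which concerns all smooth projective varieties.
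Fujino--Takagi \cite{FT} related the isolated case to the following special case of that conjecture.

\begin{conjB}
If $V$ is a projective variety of dimension $d$ over an algebraically closed field of characteristic zero, with rational singularities and $K_V\sim 0$, then Frobenius is bijective on $H^d(V_s,\sO_{V_s})$ for a dense set of reductions $V_s$.
\end{conjB}

Conjecture $\mathrm{B}_d$ is known for $d\le 2$.
The main theorem of \cite{FT} applies to a log canonical singularity $x\in X$ whose non-log-terminal locus is the single point $x$.
It says that $x\in X$ is of dense $F$-pure type provided that Conjecture $\mathrm{B}_\mu$ holds for Fujino's invariant $\mu=\mu(x\in X)$.

In this paper we remove the hypothesis on the non-log-terminal locus, and we determine what happens at every large prime, including those at which $F$-purity fails.
The failure is measured by the quasi-$F$-split height $\hgt=\hgt^1$ of Yobuko \cite{Yo} and its variants $\hgt^e$ of Tanaka--Witaszek--Yobuko \cite{TWY}.
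Height one means $F$-pure, and finite height means quasi-$F$-split.
Those two papers compute the heights of a smooth Calabi--Yau variety in terms of its Artin--Mazur height $h$.
Sato--Takagi--Yoshikawa \cite{STY} proved that a two-dimensional log canonical singularity with perfect residue field and index prime to $p$ has finite heights.

Let $x\in X$ be any log canonical singularity, and let $Z$ be the minimal log canonical center of its index one cover.
Koll\'ar's source of $Z$ \cite{Ko2} is a Calabi--Yau fibration over a finite cover of $Z$.
Let $V$ be a smooth model of its generic fiber, and put $\mu=\dim V$.
This is Fujino's invariant when $Z$ is a point.
Let $r(V)$ be the rank of the Picard--Fuchs system of the holomorphic $\mu$-form on $V$ with respect to all derivations over $\overline\Q$ (Definition \ref{def r}).

\begin{mainthm}[=Theorem \ref{main}, Corollaries \ref{cor pure}, \ref{cor all} and \ref{cor three}]
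Let $x\in X$ be a log canonical singularity over an algebraically closed field of characteristic zero.
For every closed point $s$ in a dense open subset of the base of a model, and for every $e\ge 1$,
$$\hgt^e(x_s\in X_s)=e\,(h(V_s)-1)+1 .$$
In particular $\hgt(x_s\in X_s)=h(V_s)$. Moreover:
\begin{enumerate}
\item If Conjecture $\mathrm{B}_\mu$ holds, for instance if $\mu\le2$, then $x\in X$ is of dense $F$-pure type.
\item If $\mu\le 1$, or if $\mu=2$ and the periods of $V$ vary along $Z$, then $x_s\in X_s$ is quasi-$F$-split for all $s$ in a dense open subset.
\item If $\mu=3$ and $r(V)\ge 3$, then $x_s\in X_s$ is quasi-$F$-split for a dense set of $s$.
\end{enumerate}
\end{mainthm}

It follows that Conjecture $\mathrm{C}_{n+1}$ is equivalent to Conjecture $\mathrm{B}_n$.
It also follows that the conjectures $\mathrm{B}_d$ imply the expected equality of $F$-pure and log canonical thresholds of polynomials (Corollary \ref{cor equiv}).
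We do not prove Conjecture $\mathrm{B}_3$, so Conjecture $\mathrm{C}_n$ remains open for $n\ge4$.

The difficulty in the non-isolated case is that the height jumps on special fibers of the source, along divisors that depend on $p$.
We show that these jumps do not affect the singularity.
The cohomology of a family is a sum of simple connections tensored with constant spaces, and the crystalline Frobenius factors accordingly.
On the simple factors it induces surjections between the lowest Hodge pieces of their intersection complexes, because a simple $\cD$-module is generated by that piece.
Any failure of surjectivity therefore comes from the constant factors, and is already visible on the generic fiber (Proposition \ref{key}).
We then filter the Witt dualizing module of $X_s$ by log canonical centers and apply this to each graded piece.

The role of the Hasse invariant along a center of $F$-purity was studied by Das--Schwede \cite{DS}.
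Using the horizontality of the conjugate filtration to control Hasse invariants is an idea found in Ogus \cite{Og}.
Reductions of Hodge modules modulo $p$ were studied by Dodd \cite{Do}, though we do not use that theory.
The results from Hodge theory and crystalline cohomology that we do use are stated in Section \ref{appendix}.

\section{Preliminaries on log canonical singularities}\label{sec1}

In this section the ground field $k$ is algebraically closed of characteristic zero.
A \emph{log canonical singularity} is a closed point $x$ of a normal $\Q$-Gorenstein log canonical variety $X$.
We count $X$ itself among its log canonical centers.
By \cite[Theorem 1.1]{Am}, the centers are finite in number, an intersection of centers is a union of centers, a union of centers is seminormal, and each center is normal away from the smaller ones.

\begin{setting}\label{setting lc}
Suppose that $X$ has index one at $x$.
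After shrinking, $X=\Spec R$, the module $\omega_X$ is generated by a form $\eta$, and every center contains $x$.
List the centers as $Z_1,\dots,Z_l=X$ in order of nondecreasing dimension.
Then $Z_1$ is contained in all the others.
Let $\mathfrak a_j\subseteq R$ be the radical ideal of $Z_1\cup\dots\cup Z_j$, with $\mathfrak a_0=R$.
Then $I_j=\mathfrak a_{j-1}/\mathfrak a_j$ is a nonzero ideal of $\sO(Z_j)$.

Take a dlt blow-up $(X',D)\to X$ and a projective log resolution $Y\to X'$ that is an isomorphism over the generic points of the centers of $(X',D)$.
Let $E$ be the strict transform of $D$.
Then $\mathrm{div}_Y(\eta)=G-E$, where $G$ is effective and contains no stratum of $(Y,E)$.
We count $Y$ as a stratum.
For a stratum $S$, let $E_S$ be the sum of the strata of codimension one in $S$, and let $\eta_S\in H^0(S,\omega_S(E_S))$ be the iterated residue of $\eta$.

For each $j$, choose a stratum $S_j$ that is minimal among those mapping onto $Z_j$.
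Put $\widetilde Z_j=\Spec H^0(S_j,\sO_{S_j})$, and let $V_j$ be the generic fiber of $S_j\to\widetilde Z_j$.
\end{setting}

The divisor $E_{S_j}$ does not meet $V_j$.
By adjunction, $V_j$ is a resolution of a projective variety with canonical singularities and trivial canonical divisor, so $p_g(V_j)=1$.
We need two results of Koll\'ar \cite[Theorem 1 and Corollary 11]{Ko2}:
\begin{enumerate}
\item[(K1)] The birational class of $S_j$ over $Z_j$ is independent of the choices.
\item[(K2)] If $Z_i\subseteq Z_j$, then every irreducible component of the preimage of $Z_i$ in $\widetilde Z_j$ is the image of a stratum contained in $S_j$.
\end{enumerate}

\begin{defn}
We call $V=V_1$ the \emph{Calabi--Yau fiber} of $x\in X$, and put $\mu(x\in X)=\dim V$.
For a singularity of higher index, both are defined using the index one cover.
\end{defn}

If $x\in X$ is log terminal, then $\mu=0$.
Otherwise $\mu\le\dim X-\dim Z_1-1$.

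\begin{lem}\label{trace}
We have $H^0(S_j,\omega_{S_j})=J_j\,\eta_{S_j}$ for an ideal $J_j\subseteq\sO(\widetilde Z_j)$, and the trace from $k(\widetilde Z_j)$ to $k(Z_j)$ satisfies $\Tr(J_j)=I_j$.
\end{lem}

\begin{proof}
Write $S=S_j$, and let $S'\subseteq X'$ be its image, which is normal.
The pushforward of $E_S-G|_S$ to $S'$ is the different, which is effective.
Hence $G|_S$ is exceptional over $S'$, and $H^0(S,\omega_S(E_S))=\sO(\widetilde Z_j)\eta_S$.
So the first assertion holds with $J_j$ the radical ideal of the image of $E_S$.
By (K2) and the minimality of $S$, this image is the preimage of
$$T=Z_j\cap(Z_1\cup\dots\cup Z_{j-1}).$$
In particular $I_j\subseteq J_j$, and so $I_j\subseteq\Tr(J_j)$.

Conversely, if $f\in J_j$, then $\Tr(f)$ is a function on the normalization of $Z_j$ vanishing over $T$.
Extend it by zero to the normalization of $Z_1\cup\dots\cup Z_j$.
The result is constant on the fibers of the normalization map, because $Z_j\setminus T$ is normal.
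By seminormality it descends to an element of $\mathfrak a_{j-1}/\mathfrak a_j$.
\end{proof}

\section{Preliminaries on quasi-$F$-split singularities}

Let $\kappa$ be a finite field of characteristic $p$, and put $W=W(\kappa)$.
We write $F$ and $\Ver$ for the Frobenius and Verschiebung of Witt vectors.
For a normal variety $Y$ over $\kappa$, let $W_m\omega_Y$ be the dualizing sheaf of the $W_m(\kappa)$-scheme $(Y,W_m\sO_Y)$.
It satisfies $S_2$.
The duals of restriction and of $\Ver^{m-1}$ form an exact sequence
\begin{equation}\label{eq seq}
0\to W_{m-1}\omega_Y\to W_m\omega_Y\xrightarrow{\ \rho\ }F^{m-1}_*\omega_Y .
\end{equation}
The dual of $F$ is the Cartier operator $C\colon F_*W_m\omega_Y\to W_m\omega_Y$, which is compatible with the inclusions.

\begin{defn}[\cite{Yo}, \cite{TWY}]
A point $x$ of a normal variety $X$ over $\kappa$ is \emph{$m$-quasi-$F^e$-split} if, near $x$, the map
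$$W_m\sO_X\to\sO_X\subseteq W_m\omega_X(-K_X)$$
factors $W_m\sO_X$-linearly through $F^e\colon W_m\sO_X\to F^e_*W_m\sO_X$.
The least such $m$, possibly $\infty$, is $\hgt^e(x\in X)$.
We write $\hgt=\hgt^1$.
The point is \emph{$F$-pure} if $\hgt=1$, and \emph{quasi-$F$-split} if $\hgt<\infty$.
\end{defn}

\begin{rem}\label{cover}
(1) If $\omega_{X,x}$ is generated by $\eta$, the condition says that $\eta\in C^e(W_m\omega_{X,x})$.

(2) An index one cover of degree prime to $p$ does not change $\hgt^e$.
Indeed, by the $S_2$ property it suffices to find the factorization over the regular locus of $\Spec\sO_{X,x}$, where the cover is \'etale.
There a factorization ascends by base change and descends by the normalized trace.
\end{rem}

If $Y$ is smooth and $E$ is a simple normal crossing divisor with ideal $I_E$, put
$$W_m\omega_Y(E)=\mathcal{H}om(W_mI_E,W_m\omega_Y).$$
These sheaves also carry the maps \eqref{eq seq} and $C$.
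If $E=E_1+E'$ with $E_1$ irreducible, the dual of
\begin{equation}\label{eq res}
0\to W_mI_E\to W_mI_{E'}\to W_mI_{E'|_{E_1}}\to0
\end{equation}
gives a residue map $W_m\omega_Y(E)\to W_m\omega_{E_1}(E'|_{E_1})$.
Iterating, we get residue maps to all strata.
They commute with $\rho$, $C$ and the inclusions.

\begin{lem}\label{lift}
Suppose that $(Y,E)$ is the special fiber of a smooth $W$-scheme $Y_W$ with a relative simple normal crossing divisor $E_W$.
Then there are additive maps
$$t_m\colon H^0(Y_W,\omega_{Y_W/W}(E_W))\to H^0(Y,W_m\omega_Y(E))$$
which commute with residues, and such that $\rho\circ t_m$ is reduction modulo $p$.
\end{lem}

\begin{proof}
The ghost component $(a_0,\dots,a_{m-1})\mapsto\sum_ip^i\tilde a_i^{\,p^{m-1-i}}$, where $\tilde a_i$ is any lift of $a_i$, is a finite ring homomorphism $w\colon W_m\sO_Y\to\sO_{Y_W}/p^m$.
It sends $W_mI_E$ into $I_{E_W}/p^m$, and maps \eqref{eq res} to the corresponding sequence of ideals modulo $p^m$.
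Let $t_m$ be reduction modulo $p^m$ followed by the dual of $w$.
The composite $w\circ\Ver^{m-1}$ is multiplication by $p^{m-1}$, whose dual is reduction modulo $p$.
\end{proof}

\begin{defn}[cf.~\cite{GK}]
Let $V$ be a smooth, projective, geometrically connected variety of dimension $\mu$ over a field of characteristic $p$, with $p_g(V)=1$.
Its \emph{Artin--Mazur height} $h(V)$ is the least $m$, possibly $\infty$, such that $F\ne0$ on $H^\mu(V,W_m\sO_V)$.
\end{defn}

\begin{lem}\label{height}
Let $S$ be a smooth variety over $\kappa$, projective over an affine variety.
Suppose that $S$ has a smooth lift to $W$ to which all elements of $H^0(S,\omega_S)$ lift.
Let $K$ be the fraction field of $H^0(S,\sO_S)$, and suppose that $V=S_K$ is as in the definition above.
Put $h=h(V)$ and $\Gamma_m=H^0(V,W_m\omega_S)$, with $\Gamma_m=0$ for $m\le0$.
\begin{enumerate}
\item If $h=\infty$, then $C=0$ on every $\Gamma_m$.
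\item If $h<\infty$, then $C(\Gamma_m)\subseteq\Gamma_{m-h+1}$.
There is a surjective $p^{-h}$-linear map $\Phi\colon\Gamma_1\to\Gamma_1$ such that, for all $m\ge h$, the map $C\colon\Gamma_m\to\Gamma_{m-h+1}$ satisfies $\rho\circ C=\Phi\circ\rho$.
\item We have $h<\infty$ if and only if $H^\mu_{\mathrm{crys}}(V_{\overline K})$ has a slope less than $1$.
In that case the least slope is $1-1/h$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $M_m=H^\mu(V,W_m\sO_V)$ and $M=\varprojlim M_m$.
By Grothendieck duality, $\Gamma_m$ is the Matlis dual of $M_m$ over the Artinian ring $W_m(K)$.
By Lemma \ref{lift}, the map $\rho\colon\Gamma_m\to\Gamma_1$ is surjective, so $\Ver^{m-1}\colon M_1\to M_m$ is injective for all $m$.
Equivalently, $H^{\mu-1}(V,W_m\sO_V)\to H^{\mu-1}(V,\sO_V)$ is surjective for all $m$.
In this form the property persists over $\overline K$.

Let $\epsilon\in M$ lift a generator of $M_1$.
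Over $K$ and over $\overline K$, every element of $M$ is then uniquely of the form $\sum_i\Ver^i([b_i]\epsilon)$.
If $h=\infty$, then $F\epsilon=0$, so $F=0$ on $M$.
This gives (1).
Otherwise $F\epsilon\equiv\Ver^{h-1}([a]\epsilon)$ modulo $\Ver^hM$ for some $a\in K^\times$, and
\begin{equation}\label{eq shift}
F\Ver^i([b]\epsilon)\equiv\Ver^{i+h-1}([ab^{p^h}]\epsilon)\pmod{\Ver^{i+h}M}.
\end{equation}
Define $\phi\colon M_1\to M_1$ by $\phi(b\epsilon)=ab^{p^h}\epsilon$.
This map is injective.
Dualizing \eqref{eq shift} gives (2), with $\Phi$ the dual of $\phi$.

For (3), work over $\overline K$.
If $h=\infty$, then $p=F\Ver$ kills $M$.
If $h<\infty$, then \eqref{eq shift} shows that $M$ has no $p$-torsion and that $FM=\Ver^{h-1}M$, whence $F^hM=p^{h-1}M$.
Now apply \ref{fact slopes}\,(1).
\end{proof}

Finally we fix the conventions for reduction modulo $p$.
Finitely many objects of finite type over $k$ have a model over a finitely generated subring $A\subseteq k$, which we take to be smooth over $\Z$.
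A statement holds \emph{for general $s$} if, after enlarging $A$, it holds for the fibers over all closed points $s\in\Spec A$.
Each such point lifts to a homomorphism $A\to W=W(\kappa(s))$, and we fix one.
We say that $x\in X$ is of \emph{dense $F$-pure type} (resp.\ \emph{dense quasi-$F$-split type}) if $x_s\in X_s$ is $F$-pure (resp.\ quasi-$F$-split) for a dense set of closed points $s$.
Heights are unchanged by finite extensions of $\kappa(s)$, so we may enlarge $A$ freely.
In particular, we may assume that $k=\mathbb C$.

\section{The Cartier operator in families}

\begin{setting}\label{setting family}
Let $U$ be a smooth affine complex variety with \'etale coordinates $y_1,\dots,y_z$, and let $g\colon S_U\to U$ be smooth and projective of relative dimension $\mu$.
We identify sheaves on affine schemes with their modules of sections.
Let $\cH=R^\mu g_*\Omega^\bullet_{S_U/U}$, with its Gauss--Manin connection $\nabla$ and Hodge filtration.
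By \ref{fact Deligne},
$$\cH=\bigoplus_i\cE_i\otimes Q_i,\qquad \Fil^b\cH=\bigoplus_{i,c}\Fil^{b-c}\cE_i\otimes Q_i^c .$$
Here the $\cE_i$ are pairwise non-isomorphic simple connections with filtrations, and the $Q_i=\bigoplus_cQ_i^c$ are graded vector spaces.
We normalize the degrees so that
$$\Fil^1\cE_i=0,\qquad\cL_i:=\Fil^0\cE_i\ne0 .$$
The degrees of $Q_i$ then lie in $[0,\mu]$.
Put $\cA=\End(\cH,\nabla)=\prod_i\End(Q_i)$.

For a closed point $s$ of a model, let $K_0$ be the function field of $U_s$.
Let $\Lambda$ be the completed local ring of $U_W$ at the generic point of $U_s$.
It is a discrete valuation ring with uniformizer $p$ and residue field $K_0$.
Let $\sigma$ be its Frobenius lift with $\sigma(y_j)=y_j^p$, and let $\varphi\colon\sigma^*\cH_\Lambda\to\cH_\Lambda$ be the crystalline Frobenius.
\end{setting}

\begin{lem}\label{tensor}
For general $s$ there are a permutation $i\mapsto i^+$, horizontal injections $\psi_i\colon\cE_{i^+,\Lambda}\to\sigma^*\cE_{i,\Lambda}$, and $\sigma$-linear injections $\varphi_i\colon Q_{i,W}\to Q_{i^+,W}$ with the following properties.
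\begin{enumerate}
\item After inverting $p$, we have $\varphi=\bigoplus_i\psi_i^{-1}\otimes\varphi_i$.
\item $\im\psi_i=\sigma^*\sum_{b\le0}p^{-b}\Fil^b\cE_{i,\Lambda}$ and $\varphi_i\bigl(\bigoplus_bp^{-b}Q^b_{i,W}\bigr)=Q_{i^+,W}$.
\item For all $m\ge1$, the composite $\psi_i^{(m)}$ of $m$ consecutive maps $\psi$, with target $\sigma^{m*}\cE_{i,\Lambda}$, is nonzero modulo $p$.
\item After a further enlargement of $A$, we have $i^+=i$ for all $i$ whenever $\kappa(s)=\mathbb F_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be a smooth projective compactification of $S_U\times_US_U$.
The K\"unneth formula and Poincar\'e duality give a map $H^{2\mu}_{\mathrm{dR}}(T)\to\End(\cH)$.
Its image is $\cA$ by \ref{fact Deligne}, and this remains true over $A$.
Over $W$, the map intertwines the Frobenius of $T_s$ with $p^\mu$ times conjugation by $\varphi$.
Hence conjugation by $\varphi$ induces a $\sigma$-linear automorphism $\tau$ of the algebra $\cA_W[1/p]$.
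It carries each factor $\End(Q_i)$ onto a factor $\End(Q_{i^+})$.
By the Skolem--Noether theorem it is given there by a $\sigma$-linear bijection $\varphi_i\colon Q_{i,W}[1/p]\to Q_{i^+,W}[1/p]$.
Then $(1\otimes\varphi_i)^{-1}\varphi$ commutes with $\End(Q_i)$.
So it has the form $\psi_i^{-1}\otimes1$ with $\psi_i$ horizontal, which is (1).

By \ref{fact Mazur}, the map $\psi_i^{-1}\otimes\varphi_i$ carries the tensor product of the lattices
$$\sigma^*\sum_bp^{-b}\Fil^b\cE_{i,\Lambda}\quad\text{and}\quad\bigoplus_bp^{-b}Q^b_{i,W}$$
onto $\cE_{i^+,\Lambda}\otimes Q_{i^+,W}$.
Over a discrete valuation ring, a tensor product of two lattices determines each of them up to a scalar.
Multiplying $\psi_i$ and $\varphi_i$ by a common power of $p$ therefore gives (2).
In particular both maps are integral.

By (2), the reduction of $\psi_i$ is a horizontal surjection $\overline\psi_i\colon\cE_{i^+}\to F^*\cL_i$ over $K_0$, where the target has its canonical connection.
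Composing with the Cartier operator of $\omega=\omega_{K_0}$, we obtain a surjection
\begin{equation}\label{eq c}
c_i\colon\omega\otimes\cE_{i^+}\xrightarrow{1\otimes\overline\psi_i}\omega\otimes F^*\cL_i\xrightarrow{C\otimes1}\omega\otimes\cL_i
\end{equation}
which kills the image of $\nabla$.
In characteristic zero, $\omega_U\otimes\cE_i$ is a simple right $\cD_U$-module, so it is generated by $\omega_U\otimes\cL_i$.
This remains true over $A$, and so $\omega\otimes\cE_i=\omega\otimes\cL_i+\im\nabla$ over $K_0$.
Thus $c_i(\omega\otimes\cL_{i^+})=\omega\otimes\cL_i$, and every composite $c_i^{(m)}$ of consecutive maps $c$ is nonzero.
Since $c_i^{(m)}=(C^m\otimes1)\circ(1\otimes\overline\psi{}_i^{(m)})$, this proves (3).

For (4) we use the familiar device of a level structure, as in \cite{BZ}.
Enlarge $A$ so that $3$ is invertible, there is a point $t\in U(A)$, and the monodromy on $H^\mu(g^{-1}(t),\Z_3)$ is trivial modulo $3$.
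The Frobenius eigenvalues at $s$ then lie in the torsion-free group $1+3\overline\Z_3$.
If $\kappa(s)=\mathbb F_p$, then $\tau$ is linear, and by \ref{fact slopes}\,(3) its eigenvalues are quotients of these.
So none of them is a nontrivial root of unity, and $\tau$ fixes the central idempotents of $\cA$.
\end{proof}

The next proposition is the main step in the proof of the Main Theorem.
For $\mu=0$ it recovers the surjectivity theorem of \cite{Ha} and \cite{MeS}.

\begin{prop}\label{key}
Let $S$ be a smooth complex variety, projective over an affine variety.
Suppose that the generic fiber $V$ of $S\to\Spec H^0(S,\sO_S)$ has $p_g(V)=1$.
For general $s$, if $h=h(V_s)$ is finite, then the map $\Phi$ of Lemma \ref{height} satisfies
$$H^0(S_s,\omega_{S_s})\subseteq\Phi\bigl(H^0(S_s,\omega_{S_s})\bigr).$$
\end{prop}

\begin{proof}
A Noether normalization of $H^0(S,\sO_S)$ gives a projective surjection $g\colon S\to P=\mathbb A^z$.
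Put $\mu=\dim V$ and $d=\dim S=z+\mu$.
Let $U\subseteq P$ be a nonempty principal open set over which $g$ is smooth.
We use the notation of Setting \ref{setting family}, and write $dy=dy_1\wedge\dots\wedge dy_z$.

\medskip
\noindent\emph{Step 1: the lowest Hodge pieces.}
Let $\cD$, $\cK$, $\cM^j$ and $\cM$ be as in \ref{fact Saito}.
Then $\cM=\bigoplus_i\cM_i\otimes Q_i$, where $\cM_i\subseteq\omega_U\otimes\cE_i$ is a simple $\cD$-module.
The action $\cA\otimes\cH\to\cH$ is a morphism of variations of Hodge structure.
Hence an element of $\cA$ that raises the degrees of the $Q_i$ by $c$ maps $F_l\cM$ into $F_{l-c}\cM$.
It follows that, for $0\ne q\in Q_i^b$, the finitely generated $\sO_P$-module
$$N_i=\{u\in\cM_i\mid u\otimes q\in F_{\mu-b}\cM\}$$
does not depend on $b$ or $q$.
Its restriction to $U$ is $\omega_U\otimes\cL_i$.
It has the following properties.
\begin{enumerate}
\item[(a)] $H^0(S,\omega_S)=\bigoplus_iN_i\otimes Q_i^\mu$.
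\item[(b)] The image of $\cM^0$ in $\omega_U\otimes\cH$ is $\bigoplus_iN_i\cD\otimes Q_i$.
\item[(c)] For $u\in N_i$ and $q\in Q_i^b$, the image of $u\otimes q$ under the natural map $\omega_U\otimes\Gr^b\cH\to H^{\mu-b}(S_U,\Omega_S^{z+b})$ extends to a class in $H^{\mu-b}(S,\Omega_S^{z+b})$.
\end{enumerate}
For (a), note that $H^0(S,\omega_S)=F_0\cM$ lies in $\omega_U\otimes\Fil^\mu\cH$ and is stable under the elements of degree zero of $\cA$.
Property (b) holds because $\cM_i$ is simple.
For (c), lift $u\otimes q$ to $H^0(F_{\mu-b}\cK)$, and project the complex of sheaves defining $F_{\mu-b}\cK$ onto its first term $\Omega_S^{z+b}$.

These are statements about finitely many generators, so they spread out.
The complex $\cK$ is defined over $A$, with cohomology finitely generated over the Weyl algebra $\cD_A$.
By generic freeness we may assume that this cohomology is $A$-free, so that it commutes with base change.
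By \ref{fact Saito} there is a morphism $\cK\to\cM^0$ in the derived category inducing the identity on $H^0$, and we may assume that it is defined over $A$.

From now on we work over a general $s$, with $p>d+1$, and omit the subscript $s$.
The ring $\cD$ is now $\cD_A\otimes\kappa(s)$, and (a), (b), (c) still hold.
We have $\cK\otimes^{\mathbf L}_{\cD}\sO_P=\mathbf R\Gamma(S,\Omega_S^\bullet)[d]$.
Hence the morphism $\cK\to\cM^0$ and its restriction to $U$ give compatible maps
$$H^d_{\mathrm{dR}}(S)\to\cM^0\otimes_{\cD}\sO_P,\qquad
\pi\colon H^d_{\mathrm{dR}}(S_U)\to(\omega_U\otimes\cH)/\im\nabla .$$
The inclusion of $dy\wedge\Omega^\bullet_{S_U/U}$ in $\Omega^\bullet_{S_U}$ induces a map $\iota\colon\omega_U\otimes\cH\to H^d_{\mathrm{dR}}(S_U)$, and $\pi\circ\iota$ is the quotient map.
Since $N_i\cD\subseteq N_i+\im\nabla$, property (b) gives:
\begin{enumerate}
\item[(d)] If $\iota(\xi)$ extends to a class in $H^d_{\mathrm{dR}}(S)$, then $\xi\in\bigoplus_iN_i\otimes Q_i+\im\nabla$.
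\end{enumerate}

\medskip
\noindent\emph{Step 2: the maps \eqref{eq c} satisfy $N_i\subseteq c_i(N_{i^+})$.}
Let $u=dy\otimes v\in N_i$.
Fix a homogeneous basis of $Q_{i,W}$ and a member $q$ of it, of degree $b$.
Extend $u\otimes q$ as in (c), and let $\gamma\in H^d_{\mathrm{dR}}(S)$ be the image of the extension under the Deligne--Illusie morphism \ref{fact DI}.

To compute $\gamma|_{S_U}$, choose local Frobenius lifts that send each $y_j$ to $y_j^p$.
This is possible because $g$ is smooth over $U$.
The degree one component of the morphism then sends $dy_j$ to the global form $y_j^{p-1}dy_j$, with no higher \v Cech term.
By multiplicativity, on $dy\wedge\Omega^b_{S_U/U}$ the morphism is the product of $(y_1\cdots y_z)^{p-1}dy$ with a morphism $\Omega^b_{S_U/U}[-b]\to\Omega^\bullet_{S_U/U}$ inducing the relative inverse Cartier operator.
Therefore $\gamma|_{S_U}=\iota(\xi)$ with
$$\xi=(y_1\cdots y_z)^{p-1}dy\otimes w,$$
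where $w\in\Con_b\cH$ lifts $C^{-1}(v\otimes q)$.
By \ref{fact Mazur}, we have $w\equiv p^{-b}\varphi(\tilde v\otimes q)$ modulo $p$ and $\Con_{b-1}\cH$, for any lift $\tilde v\in\cL_{i,\Lambda}$ of $v$.

As $q'$ runs through our basis, the vectors $\varphi_i(p^{-\deg q'}q')$ form a basis of $Q_{i^+,W}$.
Let $\lambda$ be the coordinate function corresponding to $q$, extended by zero to the other spaces $Q$.
For every $v'\in\cE_{i,\Lambda}$ and every $c$,
$$(\psi_i\otimes\lambda)\bigl(p^{-c}\varphi(v'\otimes q')\bigr)=p^{b-c}\,\delta_{q,q'}\,\sigma^*v'.$$
By \ref{fact Mazur} again, $\overline\psi_i\otimes\lambda$ kills $\Con_{b-1}\cH$ and sends $w$ to $F^*v$.
Thus $c_i((1\otimes\lambda)\xi)=dy\otimes v=u$.
By (d) we have $(1\otimes\lambda)\xi\in N_{i^+}+\im\nabla$, and $c_i$ kills $\im\nabla$.
This completes Step 2.

\medskip
\noindent\emph{Step 3: a formula for $\Phi$.}
We first show that $\chi=p^{1-h}\varphi^h$ is integral on $\cH_\Lambda$, and that on
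$$\cH_\Lambda/(\Fil^1+p\cH_\Lambda)=H^\mu(V,\sO_V)$$
it induces the map $\phi$ from the proof of Lemma \ref{height}.
Both assertions can be checked on each component of the geometric generic fiber of $g$.
Let $H$ be the $\mu$-th crystalline cohomology of such a component, and let $\alpha\colon H\to M$ be the map to its Witt vector cohomology.
If $\alpha(u)=\Ver m$, then $u\in\Fil^1+pH$, so $\varphi(u)\in pH$.
Moreover $\alpha(p^{-1}\varphi(u))=m$, because $M$ has no $p$-torsion.
For arbitrary $u\in H$, formula \eqref{eq shift} lets us apply this observation $h-1$ times, starting from $\varphi(u)$.
This gives both assertions.

The transpose of $\varphi$ under Poincar\'e duality is $p^\mu\varphi^{-1}$.
By Lemma \ref{tensor}\,(1), the transpose of $\chi$ has the form $\bigoplus_i\psi_i^{(h)}\otimes\lambda_i$.
Here $\lambda_i\colon Q_{i',W}[1/p]\to Q_{i,W}[1/p]$ is $\sigma^{-h}$-linear, and $i'$ is the $h$-th successor of $i$.
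Since $\chi$ is integral, Lemma \ref{tensor}\,(3) shows that each $\lambda_i$ is integral.
The map $\Phi$ is dual to $\phi$, so it is the transpose of $\phi$ followed by $C^h\otimes1$.
We conclude that
$$\Phi=\bigoplus_ic_i^{(h)}\otimes\overline\lambda_i
\quad\text{on}\quad\Gamma_1=\bigoplus_i\omega_{K_0}\otimes\cL_i\otimes Q_i^\mu .$$
As $\Phi(\Gamma_1)=\Gamma_1$, we must have $\overline\lambda_i(Q_{i'}^\mu)=Q_i^\mu$ for all $i$.
By Step 2 we have $N_i\subseteq c_i^{(h)}(N_{i'})$.
The proposition now follows from (a).
\end{proof}

\section{Main result}

\begin{thm}\label{main}
Let $x\in X$ be a log canonical singularity over an algebraically closed field of characteristic zero, with Calabi--Yau fiber $V$.
Then, for general $s$ and all $e\ge1$,
$$\hgt^e(x_s\in X_s)=e\,(h(V_s)-1)+1 .$$
\end{thm}

\begin{proof}
By Remark \ref{cover}\,(2), we may assume that we are in Setting \ref{setting lc}.
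We spread out that setting and Lemma \ref{trace}, pass to a general $s$, and omit the subscript $s$.
In particular, each $\widetilde Z_j\to Z_j$ is generically \'etale, and Proposition \ref{key} applies to every possible choice of the $S_j$.
Put $h_j=h(V_j)$ and $h=h_1$.
By (K1) and the existence of common resolutions in characteristic zero, these numbers do not depend on the choice of the $S_j$.

Put $G_m=H^0(Y,W_m\omega_Y(E))$.
Then $G_1=R\eta$, and $\rho\colon G_m\to G_1$ is surjective by Lemma \ref{lift}.
Since $W_m\omega_X$ satisfies $S_2$, there is a natural injection $G_m\to H^0(X,W_m\omega_X)$.
It is bijective by \eqref{eq seq} and induction on $m$.
By Remark \ref{cover}\,(1), we have to decide when $\eta\in C^e(G_m)$ near $x$.

Let $G_m^j\subseteq G_m$ be the common kernel of the residue maps to $S_1,\dots,S_j$.
It is stable under $C$, and we have $G^0_m=G_m$, $G_m^l=0$ and $G_1^j=\mathfrak a_j\eta$.
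An element of $\mathfrak a_j\eta$ lifts to a form over $W$ whose residues on $S_1,\dots,S_j$ vanish.
So $\rho\colon G^j_m\to G_1^j$ is surjective by Lemma \ref{lift}.
Hence the modules $L_m^j=G_m^{j-1}/G_m^j$ fit into exact sequences
\begin{equation}\label{eq L}
0\to L^j_{m-1}\to L^j_m\xrightarrow{\ \rho\ }F_*^{m-1}L_1^j\to0,\qquad L^j_1=I_j\,\eta_{S_j}.
\end{equation}
The residue map embeds $L_m^j$ in $H^0(V_j,W_m\omega_{S_j})$.
We put $L_m^j=0$ for $m\le0$ and for $m=-\infty$.

\begin{cln}\label{claim1}
$C(L_m^j)=L^j_{m-h_j+1}$ for all $m$ and $j$.
\end{cln}

\begin{proof}[Proof of Claim \ref{claim1}]
By Lemma \ref{height}, we may assume that $h_j<\infty$.
By the same lemma and \eqref{eq L}, the operator $C$ maps $L^j_m$ into $L^j_{m-h_j+1}$ and induces $\Phi\colon L_1^j\to L_1^j$ on the graded pieces.
It suffices to show that this last map is surjective.

Use $\eta_{S_j}$ to regard $\Phi$ as a map from $K=\kappa(s)(\widetilde Z_j)$ to itself.
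It preserves $I_j$, and hence the subfield $K'=\kappa(s)(Z_j)$.
As in \cite{ST}, it then commutes with the trace.
Indeed, put $q=p^{h_j}$.
By separability, $K$ is additively generated by the elements $a^qb$ with $a\in K$ and $b\in K'$, and both $\Phi\circ\Tr$ and $\Tr\circ\Phi$ send $a^qb$ to $\Tr(a)\Phi(b)$.
Lemma \ref{trace} and Proposition \ref{key} now give
$$\Phi(I_j)=\Phi(\Tr J_j)=\Tr\Phi(J_j)\supseteq\Tr J_j=I_j .$$
\end{proof}

\begin{cln}\label{claim2}
$h_j\le h$ for all $j$.
\end{cln}

\begin{proof}[Proof of Claim \ref{claim2}]
Assume that $h<\infty$.
By (K2), we may choose $S_1$ inside $S_j$.
By Claim \ref{claim1} for this choice, $C(G_h)$ has nonzero residue on $S_1$.
The residue map to $S_1$ factors through the one to $S_j$, so $C\ne0$ on $H^0(V_j,W_h\omega_{S_j})$.
By Lemma \ref{height}, this means that $h_j\le h$.
\end{proof}

If $m\le e(h-1)$, then $C^e$ kills $L_m^1=G_m/G_m^1$ by Claim \ref{claim1}.
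The image of $\eta$ in $L^1_m$ is nonzero at $x$, so $\hgt^e(x\in X)>m$.

Conversely, suppose that $m>e(h-1)$.
By the two claims, $L_1^j\subseteq C^e(L_m^j)$ for all $j$.
Put $T^j=G_m^j/C^e(G_m^j)$.
We prove the following by descending induction on $j$, the case $j=l$ being trivial:
\begin{enumerate}
\item[(i)] every associated point of $T^j$ is the generic point of some $Z_i$ with $i>j$;
\item[(ii)] the natural map $G_1^j\to T^j$ is zero.
\end{enumerate}
Assume both for $j$.
No $Z_i$ with $i>j$ is contained in $Z_j$.
So by (i), any homomorphism to $T^j$ from a module supported on $Z_j$ is zero.
This applies to the connecting map of the snake lemma for $C^e$ acting on $0\to G_m^j\to G_m^{j-1}\to L_m^j\to0$.
We get an exact sequence
$$0\to T^j\to T^{j-1}\to L_m^j/L^j_{m-e(h_j-1)}\to0 .$$
By \eqref{eq L}, the last term has no associated point other than the generic point of $Z_j$.
This gives (i) for $j-1$.
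The map $G_1^{j-1}\to T^{j-1}$ lands in $T^j$, because $L_1^j\subseteq C^e(L_m^j)$.
By (ii) it factors through $L_1^j$, which is supported on $Z_j$.
So it is zero, which is (ii) for $j-1$.

For $j=0$, assertion (ii) says that $\eta\in C^e(G_m)$.
\end{proof}

In the corollaries below, $x\in X$ is an arbitrary log canonical singularity, $V$ is its Calabi--Yau fiber, and $\mu=\dim V$.

\begin{cor}\label{cor pure}
If Conjecture $\mathrm B_\mu$ holds, then $x\in X$ is of dense $F$-pure type.
This is the case if $\mu\le2$, and in particular if the minimal log canonical center through $x$ has codimension at most three.
\end{cor}

\begin{proof}
Apply Conjecture $\mathrm B_\mu$ to the variety with trivial canonical divisor that $V$ resolves, over the algebraic closure of $k(\widetilde Z_1)$.
We get a dense set of closed points $t$ in a model of $\widetilde Z_1$ at which the Hasse invariant of $S_1\to\widetilde Z_1$ is nonzero.
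Their images $s$ are dense in $\Spec A$ and satisfy $h(V_s)=1$.
Now use Theorem \ref{main}.
Conjecture $\mathrm B_\mu$ for $\mu\le2$ is \cite[Lemma 3.3]{FT}, which rests on results of Ogus, Bogomolov--Zarhin and Joshi--Rajan.
\end{proof}

\begin{cor}\label{cor all}
The following hold for general $s$.
\begin{enumerate}
\item If $\mu\le1$, then $\hgt(x_s\in X_s)\le\mu+1$.
\item If $\mu=2$ and the period map of $S_1\to\widetilde Z_1$ on $H^2$ is not constant, then $x_s\in X_s$ is quasi-$F$-split.
\end{enumerate}
\end{cor}

\begin{proof}
A point has height one, and a curve of genus one has height at most two.
This proves (1).
For (2), apply Lemma \ref{tensor} to the family $S_U\to U$ in the proof of Proposition \ref{key}, with $S=S_1$.
Suppose that $h(V_s)=\infty$.
By Lemma \ref{height}\,(3) and Poincar\'e duality, all slopes of $\varphi$ equal $1$.
Let $m$ be the order of the permutation $i\mapsto i^+$.
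Then each $\psi_i^{(m)}$ has a single slope, which is $0$ by Lemma \ref{tensor}\,(3).
So its determinant is a unit, and every $\psi_i$ is bijective.
By Lemma \ref{tensor}\,(2), we get $\cE_i=\cL_i$ for all $i$.
Thus the Hodge filtration is horizontal, contrary to the hypothesis.
\end{proof}

To go beyond $\mu=2$, we use the variation of $V$ over $\overline\Q$.

\begin{defn}\label{def r}
Let $\overline K$ be an algebraic closure of $k(\widetilde Z_1)$.
Write $V_{\overline K}$ as the pullback of a smooth projective family $\mathcal V\to U$ over $\overline\Q$ along a dominant map $\Spec\overline K\to U$.
After shrinking $U$, apply Setting \ref{setting family} to the complexification of this family.
Since $\Fil^\mu\cH$ has rank one, it equals $\cL_i\otimes Q_i^\mu$ for a unique index $i$, which we call $0$.
We put $r(V)=\operatorname{rank}\cE_0$.
\end{defn}

Thus $r(V)$ is the dimension of the span of the holomorphic $\mu$-form and all its Gauss--Manin derivatives.
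For example, suppose that $K_V\sim0$ and that the Kodaira--Spencer map of $\mathcal V\to U$ has rank at least two.
Then $r(V)\ge3$ by the infinitesimal Torelli theorem.

\begin{cor}\label{cor three}
\begin{enumerate}
\item If $Q_0=Q_0^\mu\oplus Q_0^{\mu-1}$, then $\hgt(x_s\in X_s)\le\dim Q_0$ for a dense set of $s$.
In particular, if $\dim Q_0=1$, then $x\in X$ is of dense $F$-pure type.
\item If $\mu=3$ and $r(V)\ge3$, then $x\in X$ is of dense quasi-$F$-split type.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Put $n_0=\dim Q_0$.
Descend $\mathcal V\to U$ to a number field $L$, and take a model $\mathcal U$ of $U$ over a localization of its ring of integers.
The base of any model has closed points with prime residue field in infinitely many characteristics.
So by Lemma \ref{tensor}\,(4), there are infinitely many primes $\mathfrak p$ of $L$ such that, at the generic point of $\mathcal U_{\mathfrak p}$, the transpose $p^\mu\varphi^{-1}$ of $\varphi$ has the direct summand $\psi_0\otimes p^\mu\varphi_0^{-1}$.
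The least slope of $\psi_0$ is $0$ by Lemma \ref{tensor}\,(3).
The determinant of $p^\mu\varphi_0^{-1}$ has valuation $n_0-1$ by Lemma \ref{tensor}\,(2).
Hence $\varphi$ has a slope at most $1-1/n_0$.
By \ref{fact slopes}\,(2), this holds on a dense open subset of $\mathcal U_{\mathfrak p}$.

Choose an affine variety $T$, \'etale over $\widetilde Z_1$, with a model $T_A$ over which the family $S_1$ is the pullback of $\mathcal V$ along a dominant map $T_A\to\mathcal U$.
After any localization of $A$, the image of this map contains a nonempty open set.
So it contains a dense open subset of $\mathcal U_{\mathfrak p}$ for almost all $\mathfrak p$.
Thus the fiber over some closed point $t\in T_A$ has a slope at most $1-1/n_0$.
If $s$ is the image of $t$ in $\Spec A$, the same holds for $V_s$ by \ref{fact slopes}\,(2).
Then $h(V_s)\le n_0$ by Lemma \ref{height}\,(3), and Theorem \ref{main} applies.

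(2) The quotient $\cE_0/\Fil^0\cE_0$ has rank $r(V)-1\ge2$.
If $Q_0^b\ne0$ for some $b\le1$, then $\cH/\Fil^1\cH$ has rank at least two.
This contradicts $p_g(V)=1$, so (1) applies.
\end{proof}

\begin{rem}
The case $\dim Q_0>1$ does occur, for instance for the non-rigid families of quintic threefolds in \cite{VZ}.
There the proof leaves open whether the constant crystal $(Q_0,\varphi_0)$ is ordinary for infinitely many primes, so we cannot conclude $F$-purity in (2).
If $V$ is defined over $\overline\Q$, this crystal is all of $H^\mu(V)$.
\end{rem}

\begin{cor}\label{cor equiv}
Conjecture $\mathrm C_{n+1}$ is equivalent to Conjecture $\mathrm B_n$.
Moreover, the following are equivalent:
\begin{enumerate}
\item Conjecture $\mathrm B_d$ holds for all $d$;
\item every log canonical singularity is of dense $F$-pure type;
\item every log canonical singularity is of dense quasi-$F$-split type.
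\end{enumerate}
They imply that, for every nonzero polynomial $f$ vanishing at the origin, $\mathrm{fpt}_0(f_s)=\mathrm{lct}_0(f)$ for a dense set of $s$, as conjectured in \cite{MTW}.
\end{cor}

\begin{proof}
By \cite[Lemma 3.2 and Corollary 3.7]{FT}, Conjecture $\mathrm B_n$ implies $\mathrm B_d$ for all $d\le n$, and it follows from the isolated case of $\mathrm C_{n+1}$.
Together with Corollary \ref{cor pure}, this gives the first assertion and (1)$\Rightarrow$(2).
The implication (2)$\Rightarrow$(3) is trivial.

Assume (3).
Let $V'$ be as in Conjecture $\mathrm B_d$, with $d\ge1$ and resolution $V$.
An affine cone over $V'\times V'$ is log canonical, and its Calabi--Yau fiber is birational to $V\times V$.
So for a dense set of $s$, the crystal $H^{2d}(V_s\times V_s)$ has a slope less than $1$.
The slopes of $H^i(V_s)$ are at least $1$ for $i>d$, so $H^d(V_s)$ has a slope less than $1/2$.
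By Lemma \ref{height}\,(3), $h(V_s)=1$.
This proves (1).

Finally assume (2), and write $\mathrm{lct}_0(f)=a/N$ with $N\ge3$.
The polynomial $\tilde f=f^a+u_1^N+\dots+u_{N-1}^N$ defines a normal hypersurface.
It has log canonical threshold $1$ by the Thom--Sebastiani formula \cite[Proposition 8.21]{Ko1}, so this hypersurface is log canonical at the origin.
By Fedder's criterion, for a dense set of $s$ and all $q=p^e$, the power $\tilde f_s^{\,q-1}$ is not in the ideal generated by the $q$-th powers of the variables.
Hence some term $f_s^{aj}\prod_iu_i^{Nj_i}$ with $j+\sum_ij_i=q-1$ is not in that ideal.
Then $j_i\le(q-1)/N$ for all $i$, so $j\ge(q-1)/N$.
Letting $e\to\infty$ gives $\mathrm{fpt}_0(f_s)\ge a/N$.
The opposite inequality holds for general $s$ (see \cite{MTW}).
\end{proof}

\section{Appendix: A review of the Hodge-theoretic and crystalline results used}\label{appendix}

\begin{fact}[Deligne {\cite[4.1.1, 4.1.2, 4.2.6]{De1}, \cite[Proposition 1.13]{De2}}]\label{fact Deligne}
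Let $g\colon S_U\to U$ be smooth and projective over a smooth complex variety.
Every flat section of $R^ig_*\mathbb C$ comes from $H^i$ of any smooth compactification of $S_U$, and the flat sections form a constant sub-Hodge structure.
The local system $R^ig_*\mathbb C$ is semisimple.
Its simple constituents carry complex variations of Hodge structure, and their multiplicity spaces carry constant complex Hodge structures, in such a way that the isotypic decomposition is an isomorphism of variations.
The decomposition of the de Rham bundle is algebraic, since the Gauss--Manin connection has regular singularities.
\end{fact}

\begin{fact}[Saito {\cite[Th\'eor\`eme 5.3.1]{Sa1}, \cite[Theorem 3.21]{Sa2}}]\label{fact Saito}
Let $g\colon S\to P=\mathbb A^z$ be a projective surjection from a smooth complex variety of dimension $d=z+\mu$, smooth over a dense open set $U$.
Let $\cD$ be the Weyl algebra of $P$, filtered by order.
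The direct image of $\omega_S$ is the complex of right $\cD$-modules
$$\cK=\mathbf R\Gamma(S,\Omega_S^\bullet\otimes_{\sO_P}\cD)[d].$$
It is filtered by the subcomplexes $F_l\cK$ with terms $\Omega_S^{d-i}\otimes F_{l-i}\cD$.
Each $\cM^j=H^j(\cK)$, with the image filtration, underlies a polarizable pure Hodge module, and $\cK\cong\bigoplus_j\cM^j[-j]$.

Over $U$, the inclusion of $g^*\omega_U\otimes\Omega^\bullet_{S_U/U}[\mu]$ is a filtered quasi-isomorphism.
It identifies $F_l\cM^0|_U$ with $\omega_U\otimes\Fil^{\mu-l}\cH$.
The image $\cM$ of $\cM^0\to\omega_U\otimes\cH$ is the filtered direct summand with strict support $P$.
It is the minimal extension of $\omega_U\otimes\cH$, and $F_0\cM=H^0(S,\omega_S)$.
Morphisms of polarizable variations of Hodge structure on $U$ extend uniquely to filtered morphisms of their minimal extensions.
\end{fact}

\begin{fact}[Mazur, Ogus; see {\cite[Theorem 8.26]{BO}} and \cite{Ma}]\label{fact Mazur}
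Let $H$ be the $\mu$-th de Rham cohomology of a smooth projective scheme of relative dimension $\mu<p-1$ over the Witt vectors of a perfect field, with torsion-free Hodge cohomology.
Let $\Con_b\subseteq H/pH$ be the image of the cohomology of $\tau_{\le b}\Omega^\bullet$ of the special fiber.
Then $\varphi$ maps $\sum_cp^{-c}\Fil^cH$ bijectively onto $H$.
The image of $\sum_{c\le b}p^{-c}\Fil^cH$ reduces to $\Con_b$, and $p^{-b}\varphi$ induces the inverse Cartier isomorphism $\Gr^b(H/pH)\to\Con_b/\Con_{b-1}$.
We apply this to $\cH_\Lambda$ through the faithfully flat, Frobenius-equivariant map $\Lambda\to W(\overline K_0)$.
\end{fact}

\begin{fact}[Deligne--Illusie {\cite[Th\'eor\`eme 2.1]{DI}}]\label{fact DI}
A lift to $W_2$ of a smooth variety $S$ of dimension less than $p$ determines a morphism $\bigoplus_i\Omega^i_S[-i]\to F_*\Omega_S^\bullet$ in the derived category, inducing $C^{-1}$ on cohomology sheaves.
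It is compatible with restriction to open subsets.
Given any local Frobenius lifts $F_\alpha$, its degree one component is represented by the \v Cech cocycle
$$df\longmapsto\Bigl(\tfrac1p\,dF_\alpha^*\tilde f,\ \tfrac1p\bigl(F_\beta^*\tilde f-F_\alpha^*\tilde f\bigr)\Bigr).$$
The other components are the antisymmetrized products of this one.
\end{fact}

\begin{fact}\label{fact slopes}
Let $V$ be a smooth projective variety over a perfect field of characteristic $p$.
\begin{enumerate}
\item There is a Frobenius-equivariant map $H^i_{\mathrm{crys}}(V)\to H^i(V,W\sO_V)$, compatible with the maps to $H^i(V,\sO_V)$.
After inverting $p$, it is the projection onto the part of slope less than $1$ (Bloch, Illusie \cite[II.3.5]{Il}).
\item In a smooth projective family, the locus where $H^i_{\mathrm{crys}}$ has a slope at most a given number is open (Grothendieck, Katz \cite[Theorem 2.3.1]{Ka}).
\item Over a finite field, the linear Frobenius has the same characteristic polynomial on $H^i_{\mathrm{crys}}(V)[1/p]$ as on $\ell$-adic cohomology (Katz--Messing \cite{KM}).
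\end{enumerate}
\end{fact}

\end{document}
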